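\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\renewcommand{\qedsymbol}{Q.E.D.}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{center}
{\large\bf On the Local Isometric Embedding in $\R^3$ of Surfaces with\\ Gaussian Curvature Vanishing to Finite Order}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
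\end{center}

\begin{abstract}
We consider a smooth surface near a point where its Gaussian curvature $K$ vanishes to finite order. A $C^\infty$ local isometric embedding into $\R^3$ is shown to exist if $K$ changes sign along any finite number of $C^1$ arcs, transverse or not, provided that no sector of negative curvature is a cusp of infinite order. This covers every algebraically isolated critical point of $K$. The proviso cannot be removed: there is a smooth metric with $\nabla^2K(0)\neq0$ and no $C^{20}$ local isometric immersion. Thus finite order vanishing alone is not sufficient.
\end{abstract}

\section{Introduction}

When can a smooth two-dimensional Riemannian metric be realized, near a given point, by a surface in $\R^3$? It has recently been shown that this is not always possible \cite{OA}, even with a surface of class $C^2$ \cite{LW}. The metrics in these examples are Euclidean to infinite order at the point. The present paper concerns the opposite case, in which the Gaussian curvature $K$ vanishes to finite order, that is, some derivative of $K$ is nonzero.

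The case $K(0)\neq0$ is classical. C.-S. Lin found sufficiently smooth embeddings when $K\geq0$ \cite{L1} and when $\nabla K(0)\neq0$ \cite{L2}; for $C^\infty$ versions, under a further hypothesis in the first case, see \cite{HZ,NM}. Nonpositive curvature was treated by Han, Hong, and Lin \cite{HHL}, curvature vanishing on one curve by Han \cite{H} and Khuri \cite{K1}, and nondegenerate critical points by Khuri \cite{K2}. Han and Khuri \cite{HK} obtained sufficiently smooth embeddings when $K$ vanishes to finite order and its zero set is a pair of transverse curves. They allow further transverse curves if there are at most two regions with $K\geq0$, and a $C^\infty$ result for two curves appears in \cite{HK2}. T.-Y. Lin \cite{TL} treated two tangent curves, with $K$ positive in the cusps. Khuri conjectured in \cite{K2} that finite order vanishing always suffices. See \cite{HH} for background.

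We will use the following condition, in which $r$ is the distance to the origin.

\medskip
\noindent\textbf{Condition (S).} \textit{There are finitely many (possibly no) regular $C^1$ arcs in $K^{-1}(0)$, issuing from the origin and otherwise disjoint, which divide a neighborhood of the origin into sectors on each of which $K\geq0$ or $K\leq0$. For some $M_0\geq1$ and all small $t$, each sector with $K\leq0$ meets the circle $r=t$ in a set of length at least $t^{M_0}$.}

\begin{theorem}\label{T1}
Let $g$ be a $C^\infty$ metric near the origin in the plane. If $K$ vanishes to finite order at the origin and satisfies (S), then some neighborhood of the origin admits a $C^\infty$ isometric embedding into $\R^3$.
\end{theorem}

There is no restriction on the number of sectors, on their signs, or on the multiplicity of $K$ along the arcs, and no transversality is needed.

\begin{corollary}
A $C^\infty$ metric has a $C^\infty$ local isometric embedding into $\R^3$ in each of the following cases:

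i) $K$ vanishes to finite order, and $K^{-1}(0)$ consists of finitely many $C^1$ curves through the origin with finite orders of contact;

ii) in some smooth chart, $K$ is a positive function times a nonzero analytic function;

iii) the origin is a critical point of $K$ with finite Milnor number.
\end{corollary}

Indeed, (S) holds in case $i)$, and by Puiseux's theorem in case $ii)$. In case $iii)$, $K$ is a polynomial in a suitable smooth chart \cite{T}. The critical points not covered by $iii)$ form a set of infinite codimension \cite{T}. Our second result shows that the width requirement in (S) cannot be dropped.

\begin{theorem}\label{T2}
There is a $C^\infty$ metric near the origin, with $K(0)=|\nabla K(0)|=0$ and $\nabla^2K(0)\neq0$, such that no neighborhood of the origin admits a $C^{20}$ isometric immersion into $\R^3$. The set $K^{-1}(0)$ consists of two $C^1$ curves which meet only at the origin, where they have contact of infinite order, and $K<0$ between them.
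\end{theorem}

\begin{remark}
Theorem \ref{T2} disproves the conjecture of \cite{K2} for sufficiently smooth solutions. It also contradicts the assertion, made without proof in the remark after Theorem 1.3 of \cite{K2} and repeated in \cite{HK}, that $\nabla^2K(0)\ne0$ is enough. The cases proved in \cite{K2}, in which the Hessian is nondegenerate or has a negative eigenvalue, are not affected. We do not claim that (S) is necessary for an individual metric, or that the number $20$ is optimal.
\end{remark}

As usual, we study the Darboux equation
\begin{equation}\label{Dar}
\Phi(z):=\det{}_g\nabla^2z-K(1-|\nabla z|^2)=0.
\end{equation}
A solution with $|\nabla z|<1$ makes $g-dz^2$ flat and so yields an embedding. Conversely, every height function of an immersion solves (\ref{Dar}); see \cite{HH}. Up to quadratic error, the linearization is equivalent to
\begin{equation}\label{P}
Pu=u_{yy}+(ku_x)_x+k_0u,
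\end{equation}
where $k$ is a positive multiple of $K$. This form is due to Han (see \cite{HK}). In \cite{HK} a boundary value problem is solved in each sector. That is difficult for a hyperbolic sector lying between two elliptic ones in the $y$ direction, because characteristics are reflected back and forth across it. We pose no boundary value problems. Instead we use the fact that $x$ is monotone along all bicharacteristics of $P$ to prove one estimate on a full neighborhood. The point is that a wave loses frequency as its sector widens. The argument is modeled on Melrose's radial point estimates \cite{Me}, and it uses a multiplier of Morawetz type \cite{Mo}.

In $\S2$ we derive (\ref{P}), and in $\S3$ we extract the consequences of (S). The linear theory is developed in $\S4$, with one lemma deferred to the appendix. Theorem \ref{T1} is proved in $\S5$ and Theorem \ref{T2} in $\S6$.

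\section{The Linearized Canonical Form}

Let $N$ be the lowest order of a nonzero derivative of $K$ at the origin. We may assume $N\geq1$. Choose coordinates $(X,Y)$ such that $\p_Y^NK(0)\neq0$ and the $Y$-axis is tangent to none of the arcs. Write $H=\nabla^2z$ and $W=1-|\nabla z|^2$. Where $H_{11}\neq0$, equation (\ref{Dar}) can be solved for $z_{YY}$. Hence by Borel's lemma there is a smooth $z_0=X^2/2+O(r^3)$ such that $\Phi(z_0)$ vanishes to infinite order at the origin.

Put $j_1=N+10$ and $j_0=j_1+9$. We call a smooth function $z$ \textit{admissible} if $\|z-z_0\|_{C^{j_0}}\leq\delta_0$, where $\delta_0$ is small and fixed. We work on a small neighborhood of the origin. Through $\S5$, this neighborhood and the positive constants $c,C$ are the same for all admissible $z$.

\begin{lemma}\label{canon}
Let $T=\p_Y-(H_{12}/H_{11})\p_X$, and define coordinates by $Tx=0$, $x(X,0)=X$, $y=Y$. Then
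\[
\Phi'(z)u=\mu_1P(\mu_2u)+Q(\Phi(z),u),
\]
where $P$ has the form (\ref{P}), the functions $\mu_1,\mu_2,k/K$ are at least $c$, and
\[
|Q(\Phi,u)|\leq C(|\Phi|+|\nabla\Phi|)(|\nabla u|+|\nabla^2u|).
\]
The $C^j$ norms of the coordinate change, its inverse, $\mu_1$, $\mu_2$, $k/K$, and $k_0$ are at most $C_j(1+\|z\|_{C^{j+5}})$.
\end{lemma}

\begin{proof}
Let $\mathbf a=(\Delta z)g-H$, with indices raised. Then $\Phi'(z)u=\mathbf a^{ij}\nabla_{ij}u+2K\langle\nabla z,\nabla u\rangle$. Also $\dv\mathbf a=-K\nabla z$ and $\mathbf a\nabla W=-2(\det_gH)\nabla z$. Since $\det_gH=KW+\Phi$, it follows that
\[
\Phi'(z)u=W^{3/2}\dv(W^{-3/2}\mathbf a\nabla u)-3W^{-1}\Phi\langle\nabla z,\nabla u\rangle,
\]
\[
\mathbf a=\frac{H_{11}}{\det g}\,T\otimes T+\frac{KW+\Phi}{H_{11}}\,\p_X\otimes\p_X.
\]
Collect the terms containing $\Phi$ in $Q$. We have $T=\p_y$ and $\p_X=x_X\p_x$, so what remains is a positive multiple of $(\nu_1u_y)_y+(\nu_2Ku_x)_x$ with $\nu_1,\nu_2>0$. Take $\mu_2=\nu_1^{1/2}$ and $k=\nu_2K/\nu_1$. The bounds are the standard tame estimates for products, compositions, and flows \cite{Ha}.
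\end{proof}

The coordinate change is $C^1$ close to the identity. So, with $C_0$ large,
\begin{equation}\label{type}
|\p_y^Nk|\geq c,\qquad |\nabla^jk|\leq Cr^{N-j}\quad(j\le N),\qquad |k|\geq cr^N\ \text{ for }|y|\geq C_0|x|.
\end{equation}
Each arc is the graph of a $C_0$-Lipschitz function of $x$, on one side of $x=0$.

\section{The Curvature Near Its Zero Set}

Three properties of $k$ will be needed. The first is an inequality of Glaeser type.

\begin{lemma}\label{Gl}
$|k_x|\leq C(|k_y|+|k|^{1/2})$.
\end{lemma}

\begin{proof}
Suppose that $G:=|k_x|>C_1(|k_y|+|k|^{1/2})$ at some point, with $C_1$ large. The second derivatives of $k$ are bounded. Hence within horizontal distance $2|k|/G\leq2G/C_1^2$ there is a zero of $k$ at which $|k_x|\geq G/2$ and $|k_y|\leq2G/C_1$. Thus $k$ changes sign across a nearly vertical curve. Such a curve meets each arc at most once, which contradicts (S).
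\end{proof}

Fix an irrational $M_1>M_0$, put $M=(N+1)M_1$, and fix an integer $A>4N(2M+1)+1$. Apply the theorems of Weierstrass and Puiseux to the Taylor polynomial of $K$ of degree $A$. On each side of $X=0$ this gives
\begin{equation}\label{fact}
K=U\prod_{j=1}^N(Y-Y_j(X))+O(r^{A+1}).
\end{equation}
Here $U$ is analytic and nonzero, the remainder has gradient $O(r^A)$, and the $Y_j$ are convergent complex series in a fractional power of $|X|$. We may assume $|Y_j|\leq C_0|X|/2$.

\begin{lemma}\label{band}
There are finitely many Lipschitz functions $\chi\geq0$, each supported on one side of $x=0$, with the following properties.

i) $|\chi_x|\leq C$ and $|\chi_y|\leq C|k|$.

ii) At each point with $|k|\leq|x|^M$, one of them equals $|x|^M$.

iii) At most two of the arcs divide the support of each $\chi$ into a lower part where $k\leq0$, a middle part where $k\geq0$, and an upper part where $k\leq0$. Some parts may be absent.
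\end{lemma}

\begin{proof}
Let $\chi_1$ be a cut-off function supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. For each side and each $j$, set $\chi=|x|^M\chi_1(t)$, where $t=(Y-\re Y_j)/|X|^{M_1}$. Each $|Y_i-\re Y_j|$ is zero or comparable to a rational power of $|X|$. Hence $|Y-Y_i|\geq|X|^{M_1}/2$ for all $i$ on the edges $1\leq|t|\leq2$. By (\ref{fact}), $|K|\geq cr^{NM_1}$ on these edges, and also outside the union of the sets $|t|\leq1$. This gives $i)$ and $ii)$.

No arc meets an edge, so each arc lies inside or outside the band $|t|\leq2$. Since $M_1>M_0$, two arcs in the band cannot bound a sector with $K\leq0$. This gives $iii)$.
\end{proof}

The next lemma provides a vector field $x\p_x+\beta\p_y$ which nearly preserves $\log|k|/\log|x|$. Write $\varrho=1/|\log|x||$.

\begin{lemma}\label{dil}
There are Lipschitz functions $d_0=r,d_1,\dots,d_N$, with $d_j\geq c|y-y_j(x)|$ for some functions $y_j$, and a Lipschitz function $\Theta\geq0$ on $[0,A]^{N+1}$, vanishing for $t_0\leq3/4$, with the following property. Let $t_j$ be $\log d_j/\log|x|$ truncated to $[0,A]$, and put $\alpha=\Theta(t_0,\dots,t_N)$. Then there is a function $\beta$, locally Lipschitz for $x\neq0$ and supported in $r\leq|x|^{3/4}$, such that
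\[
|\beta|+|x\beta_x|\leq Cr,\qquad-C\varrho\leq\beta_y\leq C,
\]
\[
R:=xk_x+(\beta k)_y-\alpha k=O(\varrho|k|+|x|^A).
\]
\end{lemma}

\begin{proof}
For $j\geq1$ let $d_j=(|Y-Y_j|^2+|X|^{2A})^{1/2}$, and let $y=y_j(x)$ be the curve $Y=\re Y_j$. We first work in the sector $|y|\leq2C_0|x|$, where $r\approx|x|\approx|X|$. Put
\[
\tau_j=\frac{\log d_j}{\log|X|},\qquad\beta_j=XY_j'+\tau_j(Y-Y_j),\qquad\omega_j=\frac{d_j^{-2}}{\sum_{i\geq1}d_i^{-2}},\qquad\beta_0=\sum_{j\geq1}\omega_j\beta_j .
\]
The function $\beta_0$ is real, since the $Y_j$ occur in conjugate pairs. Let $d=\min_{j\ge1}d_j$ and $\tau=\max\tau_j$.

Suppose that $d_i\leq d_j$, and let $Z=Y_j-Y_i$, so that $|Z|\leq2d_j$. A nonzero Puiseux series satisfies $XZ'=(\log|Z|/\log|X|+O(\varrho))Z$. Since $t\log t$ is bounded on $(0,2]$,
\[
\beta_j-\beta_i=(XZ'-\tau_jZ)+(\tau_j-\tau_i)(Y-Y_i)=O(\varrho d_j).
\]
As $\omega_id_i\leq d$, we obtain $\beta_0-\beta_j=O(\varrho d_j)$ for every $j$. Therefore $V=X\p_X+\beta_0\p_Y$ satisfies $V(Y-Y_j)=\tau_j(Y-Y_j)+O(\varrho d_j)$, and (\ref{fact}) yields
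\begin{equation}\label{Vk}
Vk=\Big(\sum\tau_j+O(\varrho)\Big)k+O(|x|^A).
\end{equation}

Next let $h=\beta_0-Y$. We have $|\nabla\omega_j|\leq C\omega_j/d$, so
\[
\sum(\beta_j-\beta_0)\nabla\omega_j=O(\varrho).
\]
Moreover $|\nabla\tau_j|\leq C\varrho/d_j$, $|\tau_j-1|d_j\leq C\varrho r$, and $\sum\omega_j\tau_j=\tau+O(\varrho)$. Finally, $XY_j''$ and $Y_j'-Y_j/X$ are $O(\varrho)$. These facts give
\[
h=O(\varrho r),\qquad(h_X,h_Y)=(\tau-1)(-Y/X,1)+O(\varrho).
\]

We now pass to the coordinates $(x,y)$. With $\gamma=x_Y(0)$, we have $Vx=x+\gamma h+O(r^2)$, where the remainder has gradient $O(r)$. Put $\bar\beta=\beta_0x/Vx$. Then $x\p_x+\bar\beta\p_y=(1+O(\varrho))V$, $\bar\beta=y+O(\varrho r)$, and $|\nabla\bar\beta|\leq C$. Since $\p_y=\p_Y-(\gamma+O(r))\p_X$, we find $h_y=(\tau-1)x/X+O(\varrho)$, and hence
\[
\bar\beta_y=1+(1-\gamma y/x)h_y+O(\varrho)=\tau+O(\varrho).
\]
Let $\bar t_j=\max(1,t_j)$ and $\bar\alpha=\sum_{j\geq1}\bar t_j+\max_{j\geq1}\bar t_j$. In the sector $\bar t_j=\tau_j+O(\varrho)$, so (\ref{Vk}) shows that $\bar\beta,\bar\alpha$ satisfy the required estimate for $R$ there.

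For $|y|\geq C_0|x|$ we have $\bar t_j=1+O(\varrho)$, and by (\ref{type}), $xk_x+(yk)_y=(N+1+O(r))k$. On the overlap, $\tau=1+O(\varrho)$ and $|k_y|\leq C|k|/r$. We may therefore patch $\bar\beta$ to $y$ with a cut-off function of $y/x$, and the estimate for $R$ then holds wherever $r\leq|x|^{3/4}$. Finally, multiply $\bar\beta$ and $\bar\alpha$ by a cut-off function of $t_0$ which is $0$ for $t_0\leq3/4$ and $1$ for $t_0\geq7/8$. Its $y$-derivative is $O(\varrho/r)$. Where it differs from $1$ we have $|xk_x|\leq C|x|^{1/8}|k|$. The lemma follows.
\end{proof}

\section{Linear Theory}

Let $\mathcal Q=\{|x|,|y|<r_0\}$, with $r_0$ small. We cut off $k$ and $k_0$ outside $4\mathcal Q$. Write $D=-i\p_x$ and $\varepsilon=1/(N+6)$.

We begin with the scales attached to a large $x$-frequency $\Lambda$; compare \cite{F,Sh}. Fix a smooth positive function $\nu$ on $\R^{N+1}\setminus0$ such that $\nu(t^2a_0,\dots,t^{N+2}a_N)=t\nu(a)$ for $t>0$, and $\nu=|a_0|^{1/2}$ near the points $(\pm1,0,\dots,0)$. Define
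\[
m=\nu(\Lambda^2k,\Lambda^2\p_yk,\dots,\Lambda^2\p_y^Nk),\qquad\sigma=\frac m\Lambda,\qquad n=\max_{1\leq j\leq N}\Big(\frac{|\p_y^jk|}{\sigma^2}\Big)^{1/j}.
\]
Thus $m$ is the local $y$-frequency, $\sigma$ is a regularization of $|k|^{1/2}$, and $1/n$ is the scale on which $\sigma$ varies in $y$.

\begin{lemma}\label{scale}
We have $c\Lambda^{2/(N+2)}\leq m\leq C\Lambda$, $|k|\leq C\sigma^2$, and $c\sigma^{-2/N}\leq n\leq C\min(m,\sigma^{-2})$. Where $n<cm$, we have $\sigma^2=|k|$. Furthermore $|\nabla k|\leq C\sigma(1+n\sigma)\leq C\sigma n^{1/2}$, and
\[
\frac{|\sigma_y|}\sigma+\frac{|n_y|}n+\frac{|\sigma_{yy}|}{n\sigma}\leq Cn,\qquad
\frac{|\sigma_x|}\sigma+\frac{|n_x|}n+\frac{|\sigma_{xy}|}{n\sigma}\leq C\Big(n+\frac1\sigma\Big)=o(\Lambda^{1-\varepsilon}).
\]
\end{lemma}

\begin{proof}
The first two sentences follow from the definitions and (\ref{type}). They imply $n\leq C\Lambda^{2/3}$. On the vertical segment of length $1/n$ about a point, Taylor's formula and $\sigma^2n^N\geq c$ give $|\p_y^jk|\leq C\sigma^2n^j$. By Lemma \ref{Gl}, $|k_x|\leq C\sigma^2(n+1/\sigma)$ on the segment. Interpolating with the bound for $\p_y^{N+2}k_x$ yields
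\[
|\p_y^jk_x|\leq C\sigma^2n^j(n+1/\sigma),\qquad j\leq N+1.
\]
Now differentiate $\sigma=|k|^{1/2}$ where $n<cm$, and use the homogeneity of $\nu$ where $n\approx m$. The bounds for $n$ follow by differentiating a term which attains the maximum.
\end{proof}

Each vertical line can be partitioned into intervals $I$ of length comparable to $1/m$, which we call \textit{cells}. We take them so short that $m$ varies by a bounded factor on each, and that $|k|<\sigma^2$, hence $n\approx m$, on any cell containing a zero of $k$.

\begin{lemma}\label{cell}
On a cell $I$, each function $\varphi(y)$ satisfies
\[
\int_Im^2|\varphi|^2\leq C\int_I(|\varphi'|^2+\Lambda^2|k||\varphi|^2),\qquad
\int_Im^2|\varphi|^2\leq C\int_I(|\varphi'|^2+m^{-2}|\varphi''-\Lambda^2k\varphi|^2).
\]
\end{lemma}

\begin{proof}
Rescale $I$ to unit length. The rescaled potential $\Lambda^2|I|^2k$ is bounded in $C^{N+1}$, and one of its derivatives of order at most $N$ is bounded below. So it is bounded away from zero on a subinterval of length $c$. This and Poincar\'e's inequality give the first estimate. For the second, bound the mean of $\varphi$ by testing $\varphi''-\Lambda^2|I|^2k\varphi$ against a bump function on that subinterval.
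\end{proof}

The next lemma is proved in the appendix.

\begin{lemma}\label{weight}
Let $\fb=n^2/m+n^{3/4}$, and let $C_*$ be given. If $r_0$ is small and $\Lambda$ is large, there is a Lipschitz function $B$ on $2\mathcal Q$ with $0\leq B\leq C$ and $B_y-C_*\sigma|B_x|\geq\fb$ almost everywhere. The same holds with $y$ reversed.
\end{lemma}

For an integer $s\geq0$ and $\theta\geq1$, put
\[
w(\xi)=(1+\xi^2/\theta^2)^{-s/2},\qquad\|v\|_t=\|\langle D\rangle^tw(D)v\|_{L^2(\R^2)}.
\]
The following is our main estimate. It is essential that $\mathcal Q$ does not depend on $s$.

\begin{proposition}\label{main}
Suppose that $\|k\|_{C^{j_1+s}}+\|k_0\|_{C^{j_1+s}}\leq\Gamma\theta^s$. Then there is a constant $C_s$, depending on $s$ and $\Gamma$ but not on $\theta$ or $z$, such that all real $v\in C_c^\infty(\mathcal Q)$ satisfy
\[
\|v\|_{-1/2}+\|v_y\|_{-1/2}\leq C_s(\|Pv\|_1+\|v\|_{-1}).
\]
\end{proposition}

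\begin{proof}
We use a small constant $\eta$, independent of $s$, and a large constant $\lambda$, depending on $s$. Constants $C$ are independent of $s,\eta,\lambda$, and constants $C_s$ are independent of $\lambda$. We take $\Lambda\geq\Lambda_0$, where $\Lambda_0$ is large in terms of all of these. Let $\phi(x)=\lambda^{-1}\sinh\lambda x$.

\medskip
\textit{Step 1. Frequency decomposition.} Let $\chi_0(x)$ be a cut-off function supported in $|x|<2r_0$ and equal to $1$ for $|x|\leq3r_0/2$. A \textit{piece} is a function $\chi_0\tilde\psi(D/\Lambda)v$ with $\tilde\psi\in C_c^\infty(1-\eta,1+\eta)$ real. Fix a piece $u$, with multiplier $\psi\not\equiv0$. We write $\tilde u$ for other fixed pieces; in upper bounds, $|\tilde u|$ may stand for a finite sum of such terms. The sign $\int$ denotes integration with respect to $w(\Lambda)^2\Lambda^{-2}\,dx\,dy\,d\Lambda$, and $\iint$ denotes integration with respect to $dx\,dy$ only. Set
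\[
\se=|u_y|^2+m^2|u|^2,\qquad\sr=\sigma^2|u_x-i\Lambda u|^2,\qquad\cE=\int\phi'\se,\qquad\mathcal R=\|Pv\|_1^2+\|v\|_{-1}^2.
\]
It suffices to prove that $\cE\leq C_s\mathcal R$.

We write $\cN$ for any quantity which, for every $\delta>0$, is bounded by $\delta\cE+C'\mathcal R$, where $C'$ may depend on $\delta$ and on all the parameters except $\theta$. Any bounded range of $\Lambda$ contributes $\cN$, because $v_{yy}$ can be expressed through $Pv$ and $x$-derivatives of $v$. Since $m\geq c\Lambda^{2/(N+2)}$, the quantities $\|v\|_{-1/2}^2$ and $\int\phi'm^{-1/2}\se$ are $\cN$. So are all errors caused by $\chi_0$, which are of order $\Lambda^{-\infty}$.

Call a weight $\mu>0$ \textit{moderate} if it lies between two fixed powers of $\Lambda$, and changes by a factor at most $C$ when $\Lambda$ is doubled or $x$ is moved by at most $\Lambda^{-1+\varepsilon}$. The weights $m$, $\sigma$, $n$, $\phi'$, and $k_y^2+\sigma^2$ are moderate. For such weights,
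\begin{equation}\label{narrow}
\int\mu\big(\Lambda^{-2}|u_x-i\Lambda u|^2+\Lambda^{-4}|u_{xx}+\Lambda^2u|^2\big)\leq C\eta^2\int\mu|u|^2+\cN,
\end{equation}
\begin{equation}\label{pieces}
\int\mu|\tilde u|^2\leq C_s\int\mu|u|^2+\cN,
\end{equation}
and the same holds after applying $\p_y$ to the pieces. To see (\ref{narrow}), note that $\Lambda^{-1}u_x-iu$ and $\Lambda^{-2}u_{xx}+u$ are convolutions of $u$ with kernels of $L^1$ norm $O(\eta)$, which are $O(\Lambda^{-\infty})$ beyond distance $\Lambda^{-1+\varepsilon}$. For (\ref{pieces}), argue in the same way after inserting the identity $\int_0^\infty\psi(\xi/\Lambda')^2\,d\Lambda'/\Lambda'=\text{const}$.

By hypothesis, the Fourier transforms in $x$ satisfy
\begin{equation}\label{khat}
|\hat k(\zeta,y)|+|\hat k_0(\zeta,y)|\leq C_s\langle\zeta\rangle^{-j_1}w(\zeta).
\end{equation}
Also $w(\xi)/w(\xi')\leq C_s/w(\xi-\xi')$. In the Fourier integrals for the commutators of $\psi(D/\Lambda)$ with $k$ and $k_0$, expand $\psi(\xi/\Lambda)-\psi(\xi'/\Lambda)$ by Taylor's formula, and bound the remainders by (\ref{khat}) and Schur's test. With $\dot u=\Lambda\p_\Lambda u$, this gives
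\begin{equation}\label{equ}
Pu=k_x\dot u_x+k_{xx}\tilde u+F_0,\qquad\int\Lambda^2|F_0|^2\leq C_s(\|Pv\|_{1/2}^2+\|v\|_{-1/2}^2)=\cN.
\end{equation}
Here $\tilde u$ is the piece with multiplier $-t\psi'(t)-t^2\psi''(t)/2$. By Lemmas \ref{Gl} and \ref{scale}, the function $F=u_{yy}+(ku_x)_x$ satisfies
\begin{equation}\label{F}
|F|\leq C\Lambda(|k_y|+\sigma)|\tilde u|+|F_0|\leq Cn^{1/2}m|\tilde u|+|F_0|.
\end{equation}
We will use the identities
\begin{align}
\re\bar uF&=(\re\bar uu_y)_y+(k\re\bar uu_x)_x-|u_y|^2-k|u_x|^2,\label{I0}\\
2\re\bar u_yF&=(|u_y|^2-k|u_x|^2)_y+(2k\re\bar u_yu_x)_x+k_y|u_x|^2.\label{I1}
\end{align}

\medskip
\textit{Step 2. Two preliminary estimates.} We have
\[
u_{yy}-\Lambda^2ku=F-k_xu_x-k(u_{xx}+\Lambda^2u).
\]
By Lemma \ref{cell}, (\ref{narrow}), (\ref{pieces}), and (\ref{F}), it follows that $\cE\leq C\int\phi'|u_y|^2+C\eta^2\cE+\cN$. Now take $\eta$ small, and integrate (\ref{I0}) against $\phi'$. We obtain
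\begin{equation}\label{coer}
\cE\leq-C\int\phi'k|u_x|^2+\cN.
\end{equation}

Next let $\mathcal K=\int\phi'\Lambda^2(k_y^2+\sigma^2)|u|^2$. Integrate (\ref{I1}) against $\phi'k_y$, and use $|k_yF|\leq C\Lambda(|k_y|+\sigma)|\tilde u|+C|F_0|$. With (\ref{narrow}) and (\ref{pieces}), this gives $\mathcal K\leq C_s(\mathcal K\cE)^{1/2}+C\lambda\cE+\cN$. Hence by (\ref{F}),
\begin{equation}\label{Fbd}
\int\phi'|F|^2\leq C_s\lambda\cE+\cN.
\end{equation}

\medskip
\textit{Step 3. Energy does not concentrate where $k$ is very small.} Fix a function $\chi$ from Lemma \ref{band}. Put $b=1/\sigma$. Let $\Omega=\fb b$ on the lower and upper parts, and $\Omega=\Lambda$ on the middle part. Then $cn^{3/4}b\leq\Omega\leq C\Lambda$. Within horizontal distance $\Lambda^{-1+\varepsilon}$ of a zero of $k$, Lemma \ref{scale} gives $|k|<\sigma^2$, so that $n\approx m$ and $\Omega\approx\Lambda$. Consequently $\chi^2\Omega+1$ is moderate. We claim that
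\begin{equation}\label{Tbd}
\cT:=\int\phi'\chi^2\Omega\,\se\leq C_s\lambda\cE+\cN.
\end{equation}

On the lower part we use the current of the adiabatic invariant,
\[
J^y=b(|u_y|^2-k|u_x|^2)-b_y\re\bar uu_y+C_2bn^2|u|^2,\qquad J^x=k\re(2b\bar u_y-b_y\bar u)u_x .
\]
Let $\se_0=|u_y|^2+|k||u_x|^2+n^2|u|^2$. If $C_2$ is large, then $J^y\approx b\se_0$ and $|J^x|\leq C_*\sigma J^y$. This determines the constant $C_*$ in Lemma \ref{weight}. Since $m^2\approx\Lambda^2|k|+n^2$, we have $\se_0+\sr\approx\se+\sr$. By (\ref{I0}) and (\ref{I1}),
\begin{align*}
\dv J={}&\re(2b\bar u_y-b_y\bar u)F-(bk_y+2b_yk)|u_x|^2+k\re(2b_x\bar u_y-b_{xy}\bar u)u_x\\
&-b_{yy}\re\bar uu_y+C_2(bn^2|u|^2)_y.
\end{align*}
The coefficient $bk_y+2b_yk$ vanishes where $n<cm$. So Lemma \ref{scale} gives
\[
|\dv J|\leq C\Omega(\se_0+\sr)+Cb\,\se^{1/2}|F|.
\]

Multiply $\dv J$ by $\phi'\chi^2e^{-C_3B}$ and integrate over the lower part. We have
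\[
B_yJ^y+B_xJ^x\geq\fb J^y\geq c\Omega\se_0,
\]
so the term $C\Omega\se_0$ is absorbed for a fixed large $C_3$. The terms in which $\phi'\chi^2$ is differentiated are at most $C\lambda\phi'(\se+\sr)$, by Lemma \ref{band} $i)$. On the bounding arc $k=0$, so $J^x=0$ and $n\approx m$. Thus the flux $J^y$ through the arc has the favorable sign and is at least $c\Lambda|u||u_y|$. Since $B$ is bounded, we obtain
\begin{equation}\label{hyp}
\int_{\rm arc}\phi'\chi^2\Lambda|u||u_y|+\int_{\rm lower}\phi'\chi^2\Omega\se_0\leq C\mathcal S,
\end{equation}
where $dx\,dy$ is replaced by $dx$ in the first integral, and
\[
\mathcal S=\int\phi'\big\{\chi^2\Omega\sr+\chi^2b\,\se^{1/2}|F|+\lambda(\se+\sr)\big\}.
\]
The upper part is treated in the same way, with $y$ reversed.

On the middle part, integrate (\ref{I0}) against $\Lambda\phi'\chi^2$. The boundary terms are controlled by (\ref{hyp}), and $\Lambda|u|\leq b\,\se^{1/2}$. Hence
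\[
\int_{\rm middle}\phi'\chi^2\Lambda(|u_y|^2+k|u_x|^2)\leq C\mathcal S.
\]
On each cell which meets the middle part we have $\Omega\approx\Lambda$. Applying the first estimate of Lemma \ref{cell} to $\chi u$ on these cells, we conclude that $\cT\leq C\mathcal S$.

It remains to bound $\mathcal S$. Where $n$ is bounded, so is $b$. Therefore $n^{1/2}b\leq\delta\Omega+C_\delta$ for any $\delta>0$. By (\ref{narrow}), (\ref{pieces}), (\ref{equ}), and (\ref{F}),
\[
\mathcal S\leq(C\eta^2+C_s\delta)\cT+(C\lambda+C_sC_\delta)\cE+\cN.
\]
We now fix $\eta$ small, and then $\delta$. This proves (\ref{Tbd}).

Since $\sigma n^{1/2}\leq C\sigma^{1/(2N)}\Omega\sigma^2$, Lemma \ref{band} $ii)$ yields the following consequence. If $G$ is a set of points $(x,y,\Lambda)$ on which $|k|\leq|x|^M$, then
\begin{equation}\label{thin}
\int_G\phi'\sigma n^{1/2}|u_x|^2\leq C_s\sup_G\big(\sigma^{1/(2N)}|x|^{-2M}\big)(\lambda\cE+\cN).
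\end{equation}

\medskip
\textit{Step 4. The flux identity.} Let $q(\Lambda)=-\Lambda w'/w$, so that $0\leq q\leq s$. We show that
\begin{equation}\label{flux}
-\int\phi'k|u_x|^2=\int q\,\phi k_x|u_x|^2+\cN.
\end{equation}
Let $h$ be real, and let $u_1,u_2$ be pieces with multipliers $\psi_1,\psi_2$. In the Fourier integral for $\iint h\bar u_1u_2$, expand $\psi_1(\xi/\Lambda)\psi_2(\xi'/\Lambda)$ about the midpoint of $\xi$ and $\xi'$. We find that the imaginary part is of relative order $\Lambda^{-1}$. Up to relative order $\Lambda^{-2}$, the real part depends only on the product $\psi_1\psi_2$, and does so linearly.

Now let $u^\sharp$ be the piece with multiplier $t^{1/2}\psi(t)$, and put
\[
\Psi(\Lambda)=\re\iint\phi k_x\overline{u^\sharp}Du^\sharp .
\]
Multiply the analogue of (\ref{equ}) for $u^\sharp$ by $\phi\overline{u^\sharp}$, and take imaginary parts. The result is
\[
-\re\iint\phi'k\,\overline{u^\sharp}Du^\sharp=\tfrac12\Lambda\Psi'(\Lambda)+\im\iint\phi\overline{u^\sharp}F_0
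\]
up to errors of relative order $\Lambda^{-1}$. Up to such errors, the left side is $-\Lambda^{-1}\iint\phi'k|u_x|^2$, and $\Psi=\Lambda^{-1}\iint\phi k_x|u_x|^2$. Integrate against $w^2\,d\Lambda/\Lambda$, and integrate by parts in $\Lambda$. The errors total $O(\|v\|_{-1/2}^2)+\cN=\cN$, and (\ref{flux}) follows.

\medskip
\textit{Step 5. The flux near $x=0$.} For a small $x_0>0$, put $h=\chi_1(x/x_0)\phi/x$, with $\chi_1$ as in Lemma \ref{band}, and $\varrho_0=1/|\log x_0|$. Then
\[
0\leq h\leq\phi'\min(1,1/|\lambda x|),\qquad|h_x|\leq C\phi'/|x|.
\]
We claim that
\begin{equation}\label{inner}
\int q\,hxk_x|u_x|^2\leq C_s(\varrho_0+\lambda^{-1/4})\cE+\cN.
\end{equation}
Integrating (\ref{I1}) against $h\beta$, with $\beta$ from Lemma \ref{dil}, shows that the left side equals
\[
\int q\Big\{-h\beta_y|u_y|^2-2(h\beta)_xk\re\bar u_yu_x-2h\beta\re\bar u_yF+hR|u_x|^2+h\alpha k|u_x|^2\Big\}.
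\]
We treat the five terms in order. The first is at most $C_s\varrho_0\cE$. For the second, on the support of $\beta$ we have
\[
|(h\beta)_x||k|^{1/2}\leq C\phi'r^{3/2}/|x|\leq C\phi'|x|^{1/8}.
\]
For the third, use $h|\beta|\leq C\lambda^{-3/4}\phi'$ and (\ref{Fbd}).

For the fourth, let $G=\{\sigma^2\leq|x|^{A-1},\ |x|\leq2x_0\}$. Outside $G$ we have $h|R|\leq C\varrho_0\phi'\sigma^2$. On $G$ we have $r\leq C|x|$ by (\ref{type}), so
\[
h|R|\leq Ch(|x||\nabla k|+|k|)\leq C\lambda^{-1}\phi'\sigma n^{1/2}.
\]
By the choice of $A$, the supremum in (\ref{thin}) is at most $2x_0$. So this term also satisfies the required bound.

For the fifth, define $\alpha_\Lambda$ in the same way as $\alpha$, with each $d_j$ replaced by $d_j+1/m$. Then $|\alpha-\alpha_\Lambda|\leq C\varrho\sum\log(1+1/(md_j))$, and the mean of this over a cell $I$ is $O(\varrho)$. Also
\[
\sup_I\sigma^2|u_x|^2\leq C|I|^{-1}\int_I(\sigma^2|u_x|^2+\Lambda^{-2}|u_{xy}|^2)\,dy .
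\]
So replacing $\alpha$ by $\alpha_\Lambda$ costs $C_s\varrho_0\cE+\cN$. On the support of $\alpha_\Lambda$ we have $r+1/m\leq|x|^{3/4}$. Since $\sigma^2\leq C(r+1/m)$, this implies $\Lambda^{-1}=\sigma/m\leq C|x|^{9/8}$. Together with Lemma \ref{scale}, it follows that
\[
|(h\alpha_\Lambda)_y|\leq C\varrho_0\phi'm,\qquad|(h\alpha_\Lambda)_x|\leq C\phi'(\varrho_0\Lambda+\Lambda^{8/9}).
\]
Integrating (\ref{I0}) against $h\alpha_\Lambda$ now gives
\[
\int q\,h\alpha_\Lambda(k|u_x|^2+|u_y|^2)\leq C_s\varrho_0\cE+\cN.
\]
Since $qh\alpha_\Lambda\geq0$, this proves (\ref{inner}).

\medskip
\textit{Step 6. Conclusion.} The remaining part of the right side of (\ref{flux}) is supported in $|x|\geq x_0$, and $|\phi|\leq\phi'/\lambda$. Let $\delta$ be small in terms of $x_0$. The region $\sigma\geq\delta$ contributes at most $C_s\lambda^{-1}\delta^{-2}\cE+\cN$. By (\ref{thin}), the region $\sigma<\delta$ contributes at most $C_s\delta^{1/(2N)}x_0^{-2M}\cE+\cN$. Combining these bounds with (\ref{coer}), (\ref{flux}), and (\ref{inner}), we have
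\[
\cE\leq C_s\big(\varrho_0+\delta^{1/(2N)}x_0^{-2M}+\lambda^{-1}\delta^{-2}+\lambda^{-1/4}\big)\cE+\cN.
\]
Choose $x_0$, then $\delta$, then $\lambda$, so that the coefficient of $\cE$ is at most $1/2$. Then $\cE\leq C_s\mathcal R$.
\end{proof}

We can now solve the linear equation on a fixed disc, with a fixed loss.

\begin{theorem}\label{lin}
There is a disc $\mathcal D$ about the origin with the following property. For each $s$ there are constants $C_s,\theta_s$ such that the following holds for $\theta\geq\theta_s$. Let $z$ be admissible, and let $z-z_0$ be the restriction of a function on $\R^2$ with $C^{j_0}$ norm at most $\delta_0$ and Fourier support in $|\zeta|\leq\theta$. Let $f\in C_c^\infty(\mathcal D)$ satisfy $\|f\|_{C^j}\leq\theta^j$ for $j\leq s+4$. Then there is a compactly supported $u$ with
\[
\mu_1P(\mu_2u)=f\ \text{ in }\mathcal D,\qquad\|u\|_{C^j}\leq C_s\theta^{j+3}\quad(j\leq s).
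\]
\end{theorem}

\begin{proof}
By Bernstein's inequality and Lemma \ref{canon}, the coefficients and the coordinate change have $C^{j_1+4+j}$ norms at most $C_j\theta^j$. We may therefore work in the coordinates $(x,y)$ and ignore $\mu_1,\mu_2$.

First apply Proposition \ref{main} with the weight $\langle\xi\rangle^{-4}$. If $v$ is supported in a sufficiently small fixed square $\mathcal Q_1$, Poincar\'e's inequality in $y$ absorbs the last term. Thus
\[
\|\langle D\rangle^{-9/2}v\|_{L^2}\leq C\|\langle D\rangle^{-3}Pv\|_{L^2}.
\]
Now let $w$ be the weight with parameter $\theta$ and exponent $s+3$, and let $v\in C_c^\infty(\frac12\mathcal Q_1)$. Apply the last estimate to $w(D)v$, cut off in $x$. Use (\ref{khat}) and
\[
|w(\xi)/w(\xi')-1|\leq C_s\theta^{-1}|\xi-\xi'|/w(\xi-\xi')
\]
to bound the commutator $[P,w(D)]$, and the decay of the kernel of $w(D)$ to bound the cut-off error. This gives
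\[
\|v\|_{-9/2}\leq C_s(\|Pv\|_{-3}+\theta^{-1}\|v\|_{-1}).
\]
Since $\|v\|_{-1}\leq\delta\|v\|_{-1/2}+C_\delta\|v\|_{-9/2}$, Proposition \ref{main} yields $\|v\|_{-1/2}\leq C_s\|Pv\|_1$ for large $\theta$.

The operator $P$ is formally self-adjoint. By the Hahn-Banach theorem, there is a solution of $Pu=f$ in $\frac12\mathcal Q_1$ with
\[
\|\langle D\rangle^{-1}w(D)^{-1}u\|_{L^2}\leq C_s\|\langle D\rangle^{1/2}w(D)^{-1}f\|_{L^2}\leq C_s\theta^{1/2}.
\]
Hence $\|\p_x^ju\|_{L^2}\leq C_s\theta^{j+3/2}$ for $j\leq s+2$. Solving the equation for $u_{yy}$ and interpolating gives the same bounds for all derivatives of these orders. The Sobolev inequality at scale $1/\theta$ costs one more factor of $\theta$. Finally, multiply $u$ by a fixed cut-off function.
\end{proof}

\section{The Nash-Moser Iteration}

The solution operator of Theorem \ref{lin} depends on $s$ and $\theta$, so we use a scheme in which $s$ increases slowly. Say that $z$ is of \textit{type} $(\theta,a,\rho)$ if it satisfies the hypotheses of Theorem \ref{lin} and $|\Phi(z)|\leq\theta^{-a}$ on the disc $B_\rho\subset\mathcal D$.

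\begin{lemma}\label{step}
For each integer $a\geq30$ there is $\theta(a)$ with the following property. If $z$ is of type $(\theta,a,\rho)$, with $\theta\geq\theta(a)$ and $\rho\geq2/\theta$, then there is a function $u'$ with Fourier support in $|\zeta|\leq\theta^{5/4}$ such that
\[
\|u'\|_{C^j}\leq\theta^{j-a+5}\quad(j\leq a),\qquad|\Phi(z+u')|\leq\theta^{-3a/2}\ \text{ on }B_{\rho-1/\theta}.
\]
\end{lemma}

\begin{proof}
Let $s=5a$. Let $\chi\in C_c^\infty(B_\rho)$ equal $1$ on $B_{\rho-1/\theta}$, with $0\le\chi\le1$ and $\|\chi\|_{C^j}\leq C_j\theta^j$. Put $f=-\chi\Phi(z)$. Then $\|f\|_{C^0}\leq\theta^{-a}$, and $\|f\|_{C^j}\leq C_j\theta^j$ for every $j$. Interpolating between the orders $0$ and $2a(s+4)$ gives $\|f\|_{C^j}\leq\theta^{j-a+1}$ for $j\leq s+4$, if $\theta$ is large.

Theorem \ref{lin} provides a solution $u$ with $\|u\|_{C^j}\leq C_s\theta^{j-a+4}$ for $j\leq s$. Let $u'$ be its smooth Fourier truncation to $|\zeta|\leq\theta^{5/4}$. It satisfies the same bounds, and
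\[
\|u-u'\|_{C^2}\leq C_s\theta^{5(2-s)/4}\theta^{s-a+4}\leq\theta^{-2a}.
\]
By Lemma \ref{canon} and Taylor's formula, on $B_{\rho-1/\theta}$ we have
\[
|\Phi(z+u')|\leq C\big(\|f\|_{C^1}\|u\|_{C^2}+\|u-u'\|_{C^2}+\|u'\|_{C^2}^2\big)\leq C_s\theta^{12-2a}\leq\theta^{-3a/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $a_0=j_0+30$, let $\theta_0\geq\theta(a_0)$ be large, and put $\rho_0=\theta_0^{-1/2}$. Since $\Phi(z_0)$ vanishes to infinite order, $z_0$ is of type $(\theta_0,a_0,\rho_0)$. Set $\theta_{l+1}=\theta_l^{5/4}$ and $\rho_{l+1}=\rho_l-1/\theta_l$. Let $a_{l+1}=a_l+1$ if $\theta_{l+1}\geq\theta(a_l+1)$, and $a_{l+1}=a_l$ otherwise. Then $a_l\to\infty$. If $\theta_0$ is large, then also $\sum\theta_l^{-1}\leq\min(\delta_0,\rho_0/2)$.

Define $z_{l+1}=z_l+u_l'$ by Lemma \ref{step}. We have $\|u_l'\|_{C^{j_0}}\leq\theta_l^{-1}$ and $3a_l/2\geq5(a_l+1)/4$. So by induction $z_l$ is of type $(\theta_l,a_l,\rho_l)$. For each $j$ we have $\|u_l'\|_{C^j}\leq\theta_l^{-1}$ for all large $l$. Hence $z_l$ converges in $C^\infty$ to a solution of (\ref{Dar}) on $B_{\rho_0/2}$, with $|\nabla z|<1$.
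\end{proof}

\begin{remark}
If $a_l$ is kept constant, only finitely many derivatives of $g$ are used. Thus for each $m$, the hypotheses of Theorem \ref{T1} give a $C^m$ embedding as soon as $g\in C^{m_*}$, where $m_*$ depends on $m$, $N$, and $M_0$.
\end{remark}

\section{Nonexistence for a Cusp of Infinite Order}

We will show that smoothness spreads into a closed lens of negative curvature from both of its tips. A singularity of the metric in the middle of the lens then cannot be accommodated. This two-sided strategy is due to \cite{OA}. Its use for solutions of finite regularity, with a singular perturbation detected along a characteristic, is due to \cite{LW}. The new points here are the degenerate tips, and the placement of the lenses along a curve on which $K$ vanishes to second order.

Consider metrics $E^2dX^2+dY^2$, for which $K=-E_{YY}/E$. Let $f(X)=e^{-1/X^2}\sin(1/X)$, and define $E_0$ by
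\begin{equation}\label{E0}
\p_Y^2E_0=-(Y^2-f(X)^2)E_0,\qquad E_0(X,0)=\p_YE_0(X,0)=1.
\end{equation}
For large $l$, put $X_l=1/(l\pi)$ and
\[
\mathcal L_l=\{X_{l+1}\leq X\leq X_l,\ |Y|\leq|f(X)|\},\qquad R_l=[X_{l+2},X_{l-1}]\times[-l^{-10},l^{-10}].
\]
The \textit{tips} of the lens $\mathcal L_l$ are its two points with $f=0$. Say that $E$ is \textit{solvable on} $R_l$ if (\ref{Dar}) has a solution there with
\[
\|z\|_{C^{19,1}}\leq l,\qquad|\nabla z|\leq1/2,\qquad H_{11}\geq l^{-5}.
\]
By the Arzel\`a-Ascoli theorem, this condition is closed under $C^2$ convergence of $E$.

\begin{lemma}\label{jet}
Suppose that $E$ is smooth, and that $E-E_0$ vanishes to infinite order at the origin. If the metric has a $C^{20}$ isometric immersion near the origin, then $E$ is solvable on $R_l$ for all large $l$.
\end{lemma}

\begin{proof}
Let $h_{ij}$ be the second fundamental form. Modulo functions vanishing to infinite order at the origin, the Gauss equation reads $h_{11}h_{22}-h_{12}^2=Y^2E^2$, and on $Y=0$ the Codazzi equations read
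\[
\p_Yh_{11}=\p_Xh_{12}+h_{11}+h_{22},\qquad\p_Yh_{12}=\p_Xh_{22}-h_{12}.
\]
Suppose that $h_{11}=O(X^5)$ on $Y=0$. Then $h_{12}=O(X^3)$ there. The $Y$-derivative of the Gauss equation gives $h_{22}(h_{22}+O(X^2))=O(X^3)$, so $h_{22}=O(X^2)$. Thus $h_{ij}$, $\p_Yh_{11}$, and $\p_Yh_{12}$ all vanish at the origin. The second $Y$-derivative of the Gauss equation now gives $0=2$.

Hence $|h_{11}(X,0)|\geq cX^4$ for small $X$. Let $z$ be the height in the direction of the normal at the origin. Then $H_{ij}=(1+o(1))h_{ij}$, and $z$ or $-z$ has the required properties on $R_l$.
\end{proof}

Let $z$ be a solution as in the definition of solvability, and put $v=-H_{12}/H_{11}$. Since $|v|\leq Cl^6$, the coordinates of Lemma \ref{canon} exist near $\mathcal L_l$, and $|vf'|<1$ there for large $l$. Write (\ref{Dar}) as
\begin{equation}\label{G}
z_{YY}=G(X,Y,\nabla z,z_{XY},z_{XX}).
\end{equation}
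The principal part of its linearization is $\p_Y^2+2v\p_X\p_Y+(v^2+\kappa)\p_X^2$, where $\kappa=KWE^2/H_{11}^2$.

\begin{lemma}\label{tip}
Suppose that $E=E_0$ near a tip. If $z\in H^j$ near this tip, with $j\geq19$, then $z\in H^{j+1}$ near it.
\end{lemma}

\begin{proof}
Let $\mathcal H^t$ denote the space of functions which are $L^2$ in $y$ and $H^t$ in $x$ near the tip. It is the same in both coordinate systems for $|t|\leq2$. For $t=0$ and $t=1/2$, we show that if $\p_X^jz$ and $\p_X^{j-1}z_Y$ belong to $\mathcal H^t$, then they belong to $\mathcal H^{t+1/2}$. The other derivatives of order $j+1$ are then obtained from (\ref{G}).

Differentiate (\ref{G}) $j$ times in $X$. Besides the linearized operator applied to $\p_X^jz$, the terms of order $j+1$ on the left are $j(2v_XT+\kappa_X\p_X)\p_X^jz$. The terms of order $j$ are linear in $\p_X^jz$ and $T\p_X^{j-1}z$. Each remaining term has at most one factor of order greater than $j/2+2$, and so belongs to $\mathcal H^{t+1}$.

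Use Lemma \ref{canon}, in which now $Q=0$ and $k=\kappa x_X^2$, with the tip as origin. Let $u$ be $\p_X^jz$ times a positive factor, chosen to remove the term in $u_y$. Then
\begin{equation}\label{tipeq}
u_{yy}+(ku_x)_x+jk_xu_x+b_1ku_x+b_2u=F,\qquad F,\ F_x-b_3u_y\in\mathcal H^t,
\end{equation}
with $C^{10}$ coefficients, and $u_y\in\mathcal H^{t-1}$. The quadratic part of $k$ is a positive multiple of $y^2-f'^2(x+vy)^2$, with $f'\neq0$ and $v$ evaluated at the tip. Since $|vf'|<1$,
\[
k-xk_x\geq c(x^2+y^2)
\]
near the tip, and $k>0$ for $|y|\geq C|x|$, $y\ne0$. By elliptic regularity, $z$ is smooth where $k>0$. So on a small rectangle we may cut off $u$ in $y$ without changing the form of (\ref{tipeq}).

Let $\psi(x)$ be a cut-off function, nonincreasing in $|x|$, with support so small that $|xb_1|\leq1$ there. Cut off $u$ in $x$ outside a neighborhood of this support. Put $U=S(D)u$, where $S(\xi)=\langle\xi\rangle^t\langle\epsilon\xi\rangle^{-3}$. All bounds below are uniform as $\epsilon\to0$; in particular $\|U\|_{L^2}=O(1)$. Expanding the commutators as in (\ref{equ}), we find that on the support of $\psi$,
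\[
U_{yy}+(kU_x)_x+k_x(j+q(D))U_x+b_1kU_x+\sum_i b_i'q_i(D)U=S(D)F+F'.
\]
Here $q=\xi S'/S\geq-3$, the $q_i$ are real even symbols of order zero, and $F'$ is bounded in $\mathcal H^1$.

An operator $h(x,y)q_i(D)\p_x$ has symmetric part bounded on $L^2$. Multiplying the equation by $hU$ therefore gives
\begin{equation}\label{equi}
\iint h(U_y^2+kU_x^2)=O(1)
\end{equation}
for any fixed $h\in C^2$ supported in the support of $\psi$. The same identity holds for $V=p(D)U$, where $p=(j+\frac12+q)^{1/2}$, since $V$ satisfies an equation of the same form.

Now multiply the equation by $\alpha U_x$, where $\alpha=x\psi^2$. In the term containing $F$, integrate by parts in $x$. A double commutator with $p(D)$ costs $O(1)$, so
\[
\iint\tfrac12\alpha'(U_y^2-kU_x^2)+\alpha b_1kU_x^2+\alpha k_xV_x^2=O(1+\|\psi U_y\|_{L^2}).
\]
Apply (\ref{equi}) to $U$ with $h=\alpha'/2-\alpha b_1$, and to $V$ with $h=\psi^2$. The result is
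\[
\iint\psi^2\big(V_y^2+(k-xk_x)V_x^2\big)=\iint(\alpha'-\alpha b_1)U_y^2+O(1+\|\psi U_y\|_{L^2}).
\]
We have $\alpha'-\alpha b_1\leq2\psi^2$. Since $p\geq4$, we also have $\|\psi U_y\|_{L^2}\leq\frac14\|\psi V_y\|_{L^2}+O(1)$. Hence $\psi V_y$ and $y(\psi V)_x$ are bounded in $L^2$. The function $\varphi=\psi V$ satisfies
\[
\||D|^{1/2}\varphi\|_{L^2}^2=-2\iint y\varphi_y|D|\varphi\leq2\|\varphi_y\|_{L^2}\|y\varphi_x\|_{L^2}.
\]
Letting $\epsilon\to0$ gives $u\in\mathcal H^{t+1/2}$ and $u_y\in\mathcal H^t$. Since $\p_XT\p_X^{j-1}z=(T+v_X)\p_X^jz$, we also obtain $\p_X^{j-1}z_Y\in\mathcal H^{t+1/2}$.
\end{proof}

Let $o$ be the midpoint of the tips of $\mathcal L_l$, and let $\rho$ be the Euclidean distance to $o$. Let $\chi$ be a cut-off function supported in the interior of $\mathcal L_l$ and equal to $1$ near $o$.

\begin{lemma}\label{sing}
Let $l$ be large, let $J\geq30$ be an integer, and let $\delta>0$ be so small that $E=E_0+\delta\chi\rho^{J+1/2}$ has $K<0$ on the support of $\chi$. Then $E$ is not solvable on $R_l$.
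\end{lemma}

\begin{proof}
Suppose that $z$ is a solution. We first show that it is smooth near $\mathcal L_l\setminus\{o\}$. We use the following case of Bony's theorem \cite{B}. Let $z\in H^j_{loc}$, $j\geq6$, be a real solution of a smooth second order equation in two variables. Then $z$ is microlocally $H^{j+1}$ at the noncharacteristic points of the linearization, and microlocal $H^{j+1}$ regularity propagates along its null bicharacteristics.

Let $\omega$ be the ratio of the $y$ and $x$ frequencies. After reparametrization, the null bicharacteristics satisfy
\[
\omega^2=-k,\qquad\dot x=-2\omega^2,\qquad\dot y=2\omega,\qquad\dot\omega=-k_y+\omega k_x.
\]
Since $|vf'|<1$, we have $k_y\neq0$ on $\p\mathcal L_l$ except at the tips. Hence $x$ is strictly monotone along each bicharacteristic over $\mathcal L_l$, apart from the fixed points at the tips. On its limit sets $\omega=k=k_y=0$, so it tends to a tip in both directions. Starting from any point other than $o$, it avoids $o$ in at least one direction. Thus Lemma \ref{tip} and Bony's theorem improve $H^j$ to $H^{j+1}$ near every point of $\mathcal L_l\setminus\{o\}$. Smoothness follows by induction.

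Near $o$ the equation is strictly hyperbolic, with characteristic fields $T_\pm=\p_Y+c_\pm\p_X$, where $c_\pm=v\pm\sqrt{-\kappa}$. Put $U_\pm=T_\mp\p_X^jz$, where $19\leq j\leq J$. Suppose that $\p_X^iz$ and $\p_X^{i-1}z_Y$ are bounded for $i\leq j$. Differentiating (\ref{G}) then gives, away from $o$,
\begin{equation}\label{tr}
T_\pm U_\pm=-\frac{EW}{H_{11}}\,\p_X^jE_{YY}+O(|U_+|+|U_-|+\rho^{-1/2}).
\end{equation}
Take a small square centered at $o$ in characteristic coordinates $(a,b)$. On its boundary $U_\pm$ are bounded. From any point, integrate each equation in (\ref{tr}) out to the boundary, in the direction in which $|a|+|b|$ increases, and apply Gronwall's inequality in $|a|+|b|$. For $j<J$ the source is $O(\rho^{-1/2})$, so $U_\pm$ are bounded and we may pass to $j+1$. For $j=J$ the source is $O(\rho^{-3/2})$, so $U_\pm=O(\rho^{-1/2})$.

Now take $j=J$, and choose the sign so that $c:=c_\pm(o)\neq0$. Integrate (\ref{tr}) across the whole square, along the characteristic through $o+(d,0)$. It follows that the integral of $EWH_{11}^{-1}\p_X^JE_{YY}$ stays bounded as $d\downarrow0$. On the other hand, by rescaling and dominated convergence, $d^{1/2}$ times this integral tends to a nonzero multiple of
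\[
I(\mu)=\int_\R\big(\p_X^J\p_Y^2(X^2+Y^2)^{\mu/2}\big)(1+cY,Y)\,dY,\qquad\mu=J+\tfrac12.
\]
For $\re\mu<-1$, direct integration gives
\[
I(\mu)=c^2(1+c^2)^{-1-\mu/2}\,\frac{\sqrt\pi\,\Gamma(-\frac{\mu+1}2)}{\Gamma(-\frac\mu2)}\,(\mu+1)\mu\cdots(\mu-J).
\]
By analytic continuation this holds for $\re\mu<J+1$. Thus $I(J+\frac12)\neq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For each large even $l$, apply Lemma \ref{sing} with $J=l$ and $\delta$ very small, and mollify the perturbation. Since solvability is a closed condition, we obtain a smooth function $e_l$ supported in the interior of $\mathcal L_l$, with $\|e_l\|_{C^l}\leq e^{-l}$. It is such that $E_0+e_l$ is not solvable on $R_l$ and has $K<0$ on the support of $e_l$. Both properties persist under small $C^2$ perturbations on $R_l$. The sum $e=\sum e_l$ is smooth, vanishes to infinite order at the origin, and equals $e_l$ on $R_l$.

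Now let $f_1(X)$ be smooth, positive for $X\neq0$, and vanishing to infinite order at $0$. Define $E_1$ by (\ref{E0}), with $f^2+f_1^2$ in place of $f^2$. If $f_1$ is chosen small enough in $C^2$ on each $R_l$, then $E=E_1+e$ still has the two properties for every large even $l$. By Lemma \ref{jet}, the metric $E^2dX^2+dY^2$ has no $C^{20}$ isometric immersion near the origin.

Its curvature is negative on the supports of the $e_l$, and equals $Y^2-f^2-f_1^2$ elsewhere. Thus $K_{YY}(0)=2$, and $K^{-1}(0)$ consists of the curves $Y=\pm(f^2+f_1^2)^{1/2}$. These are $C^1$, since their slopes are at most $|f'|+|f_1'|$.
\end{proof}

\section{Appendix}

Here we prove Lemma \ref{weight}. Call a Lipschitz curve $x=x(y)$ in $3\mathcal Q$ \textit{slow} if $|x'|\leq C_*\sigma$. We write $m(y),n(y),\sigma(y)$ for values along the curve. The main point is that every slow curve satisfies
\begin{equation}\label{slow}
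\int\fb\,dy\leq C.
\end{equation}

Granting this, let $\tilde\chi(x)$ be a cut-off function supported in $|x|<3r_0$ and equal to $1$ for $|x|\leq2r_0$. Define $B(x,y)$ as the supremum of $\int\tilde\chi\fb\,dy$ over all solutions of $x'=C_*\tilde\chi\sigma\vartheta(y)$, $|\vartheta|\leq1$, which start on the line $y=-2r_0$ and end at $(x,y)$. For fixed $\Lambda$ the data are Lipschitz, and hence so is $B$. It is bounded by (\ref{slow}). Prolonging curves with $\vartheta=\pm1$ gives the differential inequality.

To prove (\ref{slow}), let $p_y$ be the Taylor polynomial of degree $N$ of $k(x(y),\cdot)$ at $y$. Let $J$ be a short interval containing $y$, with $|J|\geq1/m(y)$, and put $S=\sup_J|k(x(y),\cdot)|$. By (\ref{type}) and the equivalence of norms on polynomials, $S\geq c|J|^N$ and $|\p_y^jk|\leq CS|J|^{-j}$ on this segment. The definition of $m$ then gives $\Lambda^2S|J|^2\geq c$, and so $\sigma\leq CS^{1/2}$ on the segment.

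If $|x-x(y)|\leq t:=C_4|J|S^{1/2}$, then Lemma \ref{Gl} gives
\[
\sup_J|k(x,\cdot)-k(x(y),\cdot)|\leq Ct(S/|J|+S^{1/2})+Ct^2=o(S).
\]
Here $o(\cdot)$ refers to $r_0\to0$ and $\Lambda\to\infty$. So $\sigma\leq CS^{1/2}$ on this rectangle, with $C$ independent of $C_4$. For large $C_4$ the curve therefore stays in the rectangle. We conclude that for all points $y'\in J$ of the curve,
\begin{equation}\label{stab}
\sigma(y')\leq CS^{1/2},\qquad\sup_J|p_{y'}-p_y|=o(1)\sup_J|p_y|.
\end{equation}
Let $\delta=1/(4N(N+1))$. By Hurwitz's theorem and compactness, the complex roots within distance $|J|$ of $J$ move by at most $\delta|J|$ when we pass from one of these polynomials to another.

Next, $p_y$ has a root within $C/n(y)$ of $y$, because $|p_y^{(j)}(y)|\geq cn(y)^j|p_y(y)|$ for some $j\geq1$. Fix a large $L$, and let $I_y=[y-L/n(y),y+L/n(y)]$. We claim that no $N+1$ of these intervals are pairwise disjoint.

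Suppose otherwise, and consider a block of $q\geq2$ consecutive centers, with convex hull $J$. We show by induction on $q$ that each $p_y$, $y\in J$, has at least $q$ roots within $q\delta|J|$ of $J$. Split the block at its largest gap, which has length at least $|J|/N$. For each sub-block, with $q'<q$ centers, the polynomials at its centers have $q'$ roots within $q'\delta|J|$ of its hull. If $q'=1$, this holds because $C/n\leq C|J|/L$. Passing to $p_y$ moves these roots by at most $\delta|J|$. The two sets of roots remain disjoint, since $q\delta<1/(2N)$. This completes the induction. Taking $q=N+1$ contradicts $\deg p_y=N$, and the claim follows.

A family of compact intervals with no $N+1$ disjoint members can be pierced by $N$ points. So there are $N$ points of the curve such that every $y$ lies at distance $d\leq L/n(y)$ from one of them, say $y_*$. In particular $\int n^{3/4}dy\leq C$.

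Apply (\ref{stab}) at $y$, with $|J|=\max(d,1/m(y))\leq C/n(y)$. Then $S\leq C\sigma(y)^2$, so $m(y_*)\leq Cm(y)$. If $d\leq1/m(y_*)$, the same argument at $y_*$ gives $m(y)\leq Cm(y_*)$. Therefore
\[
\frac{n(y)^2}{m(y)}\leq C\min\Big(m(y_*),\frac1{d^2\,m(y_*)}\Big).
\]
The right side has bounded integral in $d$. This proves (\ref{slow}).\hfill Q.E.D.

\end{document}
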